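\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\mathfrak p}\newcommand{\fP}{\mathfrak P}
\newcommand{\q}{\mathfrak q}\newcommand{\fQ}{\mathfrak Q}\newcommand{\fl}{\mathfrak l}
\newcommand{\bchi}{\boldsymbol\chi}\newcommand{\one}{\mathbf 1}
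\DeclareMathOperator{\St}{St}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title{Functoriality of Darmon periods over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any number field, and let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over $F$, of weight two and Steinberg at a prime $\p$. Each quaternion algebra split at $\p$ to which $\pi$ transfers gives, for each choice of signs at infinity, a $\p$-adic \emph{Darmon period} of $\pi$. We prove that all of these periods agree, and that they are unchanged by quadratic base change and by cyclic base change in which $\p$ splits. We deduce the $p$-adic uniformisation conjecture of Guitart, Masdeu and \c{S}eng\"un for elliptic curves with rational $j$-invariant over every solvable or cubic number field. The proof compares theta elements that are allowed to ramify at one auxiliary prime.
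\end{abstract}
\maketitle

\section{Introduction}

In \cite{Dar}, Darmon proposed a $p$-adic substitute for Heegner points over real quadratic fields. His construction has been extended to imaginary quadratic base fields \cite{Tri}, to quaternion algebras over totally real fields \cite{Gre}, and finally to all number fields \cite{GMS}. In each case an integral on the $p$-adic upper half-plane produces an element of $\C_p^\times$, well defined modulo a lattice of periods. To obtain a point on an elliptic curve, one must know that this lattice is commensurable with the Tate lattice of the curve.

Over totally real fields this is a theorem of Spie\ss{} \cite{Spi20} and of Gehrmann--Rosso \cite{GR}. Both proofs deform Galois representations attached to Hilbert modular forms, and this tool is missing over a general field. In this paper we show that the periods can nonetheless be compared with one another, on different quaternion algebras and over different fields. This transports the totally real theorem to fields of any signature.

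\subsection{Set-up}
Fix a prime $p$ and an isomorphism $\C\cong\Qb$. For a $p$-adic field $k$, put
\[
X(k)=\Hom_{\mathrm{cts}}(k^\times,\Z_p),\qquad V(k)=\Hom_{\Z_p}(X(k),\Qb).
\]
The natural map $k^\times\to V(k)$ has finite kernel. If $k'/k$ is Galois, then $V(k)=V(k')^{\Gal(k'/k)}$.

Let $F$ be a number field and $\p\mid p$ a prime of $F$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of \emph{weight two}, that is, cohomological for the trivial coefficient system. Assume that $\pi_\p$ is the Steinberg representation. Let $B/F$ be a quaternion algebra, split at $\p$, such that $\pi$ has a Jacquet--Langlands transfer $\pi^B$ to $G=B^\times/F^\times$. A \emph{sign} is a character $\epsilon$ of $\pi_0(G(F_\infty))$.

These data determine an \emph{automorphic $\cL$-invariant}
\[
\cL_\p(\pi,B,\epsilon)\in V(F_\p),
\]
which takes the value $1$ on $\ord_\p$; see \S\ref{sec:L}. We call the line $\Lambda_\p(\pi,B,\epsilon)$ that it spans the \emph{Darmon period}, and we omit $B$ from the notation when $B=M_2(F)$. In adelic form, the non-archimedean case of \cite[Conj.~1.1]{GMS} reads as follows (see Remark~\ref{rem:lattice}).

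\begin{conjecture}\label{conj}
Suppose that $\pi$ is attached to a modular elliptic curve $E/F$ with split multiplicative reduction at $\p$. Then for every $B$ and $\epsilon$, the line $\Lambda_\p(\pi,B,\epsilon)$ is spanned by the Tate period $q_E$.
\end{conjecture}

\subsection{Main results}
The conjecture predicts in particular that the period depends only on $\pi$. This prediction makes sense whether or not there is an elliptic curve, and we prove it in general.

\begin{mainthm}\label{thmA}
For every number field $F$ and every $\pi$ as above, $\cL_\p(\pi,B,\epsilon)$ is independent of $B$ and of $\epsilon$.
\end{mainthm}

If $F'/F$ is cyclic, the base change $\pi_{F'}$ of \cite{Lan} has weight two and is Steinberg at the primes above $\p$. In particular it is cuspidal.

\begin{mainthm}\label{thmB}
Let $F'/F$ be cyclic of prime degree $d$, and let $\fP\mid\p$ be a prime of $F'$. If $d=2$, or if $\p$ splits in $F'$, then $\Lambda_\fP(\pi_{F'})=\Lambda_\p(\pi)$ in $V(F'_\fP)$.
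\end{mainthm}

Call an extension \emph{solvable} if it is a tower of cyclic extensions.

\begin{mainthm}\label{thmC}
Let $F_0$ be totally real, and let $F/F_0$ be solvable or cubic. Let $E/F$ be a modular elliptic curve with split multiplicative reduction at $\p$, whose $j$-invariant is that of a modular elliptic curve over $F_0$. Then Conjecture~\ref{conj} holds for $E$.
\end{mainthm}

For $F_0=\Q$ both modularity hypotheses are automatic \cite{BCDT,Lan,JPSS}. There is no condition on $p$, on the signature of $F$, on the ramification of $\p$, or on the reduction of $E$ at other primes. The $\p$-adic Darmon points of these curves are therefore defined unconditionally.

\subsection{The method}
Theta elements interpolate twisted central $L$-values, and the leading term of a theta element at a trivial zero is a product of $\cL$-invariants. A factorisation of $L$-functions therefore gives a relation between $\cL$-invariants. In the cyclotomic direction, one learns only the value of a product of linear forms at a single point of $X(F_\p)$.

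We instead realise a fixed multiple of \emph{every} $\ell\in X(F_\p)$, modulo $p^n$, as the component at $\p$ of a global character. The price is ramification at one auxiliary prime $\q$. Letting $n$ grow gives an identity of polynomials in $\ell$, and unique factorisation separates the linear factors.

Two difficulties remain. First, $\q$ contributes a factor such as $a_\q-2$, whose valuation we cannot control without a Galois representation. We run two comparisons at once, with factors $a_\q-2$ and $a_\q+2$; one of these divides $4$. Second, base change of degree $d$ needs $d$ central values to be non-zero simultaneously. We pass to an auxiliary tower over which the $d$ characters involved can be chosen to be Galois conjugate.

\subsection{Comparison to relevant literature}
Over $\Q$, Conjecture~\ref{conj} is due to Darmon \cite{Dar}, Dasgupta--Greenberg \cite{DG} and Longo--Rotger--Vigni \cite{LRV}. Invariance under Jacquet--Langlands transfer was posed as a problem in \cite[Rem.~6.6]{Spi14}, and it was settled for totally real $F$ in \cite{Spi20,GR}. Invariance under base change is predicted in \cite{Geh21}.

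The idea of deducing functoriality from Artin formalism and exceptional zero formulae is due to Gehrmann \cite{Geh19}. For the cyclotomic $\cL$-invariant, he treats independence of signs on $\PGL_2$, abelian base change, and transfer to totally definite algebras. His results rest in part on a non-vanishing hypothesis and on restrictions on $\pi$ and $F$. Base change from $\Q$ to an imaginary quadratic field, with $B=M_2(F)$, is treated in \cite[Prop.~10.2]{BW} and \cite[\S4.2]{VW}. We use Galois invariance of the $\cL$-invariant in the same way as \cite{Geh19,VW}. To our knowledge, Theorem~\ref{thmA} is new already for imaginary quadratic $F$.

The formalism of \S\ref{sec:theta} is that of Spie\ss{} \cite{Spi14}, Dasgupta--Spie\ss{} \cite{DS} and Bergunde--Gehrmann \cite{BG}; see also \cite{Dep,HM}. We give the arguments because we need uniformity in $\q$. Theta elements at auxiliary primes go back to Mazur--Tate \cite{MT}; compare the horizontal $p$-adic $L$-functions of \cite{KN}. Galois conjugation of characters is used to obtain non-vanishing in \cite{Roh}.

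\section{Preliminaries and automorphic $\cL$-invariants}\label{sec:L}

\subsection{Notation}
Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and let $r$ be the number of archimedean places at which $B$ splits. At an unramified prime $\q$, write $a_\q\in\cO$ for the eigenvalue on $\pi$ of the Hecke operator $\mathsf T_\q$. If $B$ splits at a prime $v$, put
\[
\St_v=C^\infty(\mathbb P^1(F_v),\Z)/\Z=C_c^\infty(F_v,\Z).
\]
The matrix $t_a=\operatorname{diag}(a,1)$ acts on $\St_v$ by $f(x)\mapsto f(x/a)$.

For $\ell\in X(F_v)$, define $\Phi_\ell$ on $F_v^2\setminus\{0\}$ by $\Phi_\ell(x,y)=\ell(y)$ if $|x|\le|y|$, and $\Phi_\ell(x,y)=\ell(x)$ otherwise. Then $c_\ell(g)=\Phi_\ell-\Phi_\ell\circ g^{-1}$ defines, for each $n$, a cocycle on $\PGL_2(F_v)$ with values in $\St_v/p^n$. Evaluating at $(x,1)$ gives
\begin{equation}\label{eq:cl}
c_\ell(t_a)=\ell\cdot(\one_{a\cO_v}-\one_{\cO_v})-\ell(a)\one_{a\cO_v}.
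\end{equation}

\subsection{Cohomology of $S$-arithmetic groups}
Let $S$ be a set of primes above $p$ at which $B$ splits and $\pi$ is Steinberg. Let $U=\prod U_v\subset G(\A_f)$ be open and compact, with $(\pi^B_f)^U\ne0$. For $v\in S$ we take $U_v$ to be the Iwahori subgroup fixing $\one_{\cO_v}$.

Put $(D,i_0)=(\Z,0)$ if $B$ is a division algebra, and $(D,i_0)=(\operatorname{Div}^0\mathbb P^1(F),1)$ if $B=M_2(F)$. For $S'\subset S$, define
\begin{gather*}
\cM_{S,S'}=D\otimes\bigotimes_{v\in S'}\St_v\otimes\ \Z[G(\A_f^S)/U^S]\otimes\epsilon,\\
H^i_{S,S'}(A)=H^{i-i_0}\big(G(F),\Hom(\cM_{S,S'},A)\big).
\end{gather*}
Thus $H^i_{\emptyset,\emptyset}(\C)$ is the $\epsilon$-part of the compactly supported cohomology of the locally symmetric space of level $U$. Write $H^i_{S,S'}[\pi]$ for the generalised Hecke eigenspace of $\pi$ in $H^i_{S,S'}(\Qb)$. The following is standard; compare \cite[\S6.1]{Spi14} and \cite[\S1]{GP}.

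\begin{proposition}\label{prop:coh}
\begin{enumerate}
\item[(i)] The $\cO$-module $H^i_{S,S'}(\cO)$ is finitely generated. It equals $\varprojlim_n H^i_{S,S'}(\cO/p^n)$, and its extension of scalars to $\Qb$ is $H^i_{S,S'}(\Qb)$.
\item[(ii)] For $v\in S'$, evaluation at $\one_{\cO_v}$ gives $H^i_{S,S'}[\pi]\cong H^i_{S\setminus v,S'\setminus v}[\pi]$. In particular $H^r_{S,S}[\pi]\cong(\pi_f^B)^U$.
\item[(iii)] For $v\in S'$, cup product with $c_{\ord_v}$ gives $H^i_{S,S'}[\pi]\cong H^{i+1}_{S,S'\setminus v}[\pi]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_0$ and $C_1$ be the groups of chains on the Bruhat--Tits tree at $v$. There are exact sequences
\[
0\to C_1\to C_0\to\Z\to0,\qquad 0\to C_0\to C_1\to\St_v\to0,
\]
where an oriented edge maps to the indicator function of the ends beyond it. Using one of these at each prime of $S$, we resolve $\cM_{S,S'}$ by finite sums of modules induced from twists of $D$ on arithmetic groups. Arithmetic groups and their cusp stabilisers are of type $FP_\infty$. Hence $\cM_{S,S'}$ has a resolution by finite free $\Z[G(F)]$-modules, which gives (i).

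The $\pi$-part of the cohomology of a locally symmetric space for $G$ is cuspidal. It is a sum of copies of the invariants of $\pi_f^B$, with exactly one copy in degree $r$ and sign $\epsilon$ \cite{Har}, \cite[\S1.1]{GP}. Now $\St_v$ has no spherical vector, and reversing the edge negates its Iwahori-fixed vector. So placing $C_0$ at $v$ gives no $\pi$-part, whilst placing $C_1$ at $v$ gives $H^i_{S\setminus v,S'\setminus v}[\pi]$. The second sequence now gives (ii). Up to sign, $c_{\ord_v}$ is the push-out of the first sequence along $C_1\to\St_v$, and this gives (iii).
\end{proof}

\subsection{The $\cL$-invariant}
By (i), cup product with $c_\ell$ is defined with coefficients in $\cO$, and hence in $\Qb$. For $S=\{\p\}$ it commutes with the Hecke algebra of $G(\A_f^\p)$, which acts irreducibly on $H^r_{S,S}[\pi]$. Schur's lemma and (iii) therefore justify the following.

\begin{definition}
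The $\cL$-invariant $\cL=\cL_\p(\pi,B,\epsilon)$ is the linear form on $X(F_\p)$ such that
\[
x\cup c_\ell=\cL(\ell)\,x\cup c_{\ord_\p}\qquad\text{for all }x\in H^r_{\{\p\},\{\p\}}[\pi].
\]
\end{definition}

It does not depend on $U$, since shrinking $U$ is injective on $\pi$-parts. By (ii), the same relation holds for all $x\in H^r_{S,S}[\pi]$ whenever $\p\in S$.

\begin{remark}\label{rem:lattice}
Forgetting supports is an isomorphism on $\pi$-parts, so this is the invariant of \cite{Spi20,GR,GP}. Suppose that $\pi$ comes from an elliptic curve $E$. Take an eigenclass $x$ with coefficients in $\Z$, and replace $\ell$ by the identity of $F_\p^\times$. The values of the resulting cup product on homology form the period lattice. One recovers Darmon's multiplicative integrals by using $x-\tau y$ in place of $\Phi_\ell(x,y)$, which changes the cocycle by a coboundary. Every period $q$ satisfies $\ell(q)=\cL(\ell)\ord_\p(q)$ for all $\ell$, and some period has non-zero valuation. Thus the lattice is commensurable with $q_E^\Z$ exactly when $q_E$ spans $\Lambda_\p(\pi,B,\epsilon)$.
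\end{remark}

\section{Theta elements}\label{sec:theta}

\subsection{Toric data and test vectors}
If $B=M_2(F)$, let $T\subset G$ be the diagonal torus. Otherwise let $T=K^\times/F^\times$, where $K\subset B$ is a quadratic field that splits at $S$ and at the archimedean places where $B$ splits. Wherever $T_v$ is split, we identify $G_v$ with $\PGL_2(F_v)$ so that $T_v=\{t_a\}=F_v^\times$.

Let $\chi$ be a character of finite order of $T(F)\backslash T(\A)$. Whenever $T_v$ is compact, assume that $\chi_v^{-1}$ occurs in $\pi_v^B$. Since $\pi_0(T(F_\infty))=\pi_0(G(F_\infty))$, we may take $\epsilon=\chi_\infty$.

Choose a non-empty finite set $\Sigma$ of primes, disjoint from $S$, so that every prime $v\notin S\cup\Sigma$ satisfies the following:
\begin{itemize}
\item $v\nmid p$, and $F/\Q$, $B$, $T$, $\pi$ and $\chi$ are unramified at $v$;
\item $U_v$ is the hyperspecial subgroup given by a fixed maximal order of $B$, and if $B$ is a division algebra, this order contains the integers of $K$ locally at $v$.
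\end{itemize}
At such primes we take $U_v=\PGL_2(\cO_v)$ when $T_v$ is split.

We use the standard additive character $\mathbf e=\mathbf e_\Q\circ\operatorname{Tr}_{F/\Q}$. If $T_v$ is split and $\varphi\in\pi_v$ has Kirillov function $W_\varphi$, put
\[
Z_v(\varphi,\xi)=\int_{F_v^\times}W_\varphi(a)\xi(a)\,d^\times a,
\]
where $\cO_v^\times$ has volume $1$ if $v$ is finite. This converges for unitary $\xi$. For $f\in\St_v$ we have $W_f(a)=|a|\widehat f(a)$.

Define $\phi=\otimes\phi_v\in\pi_f^B$ as follows.
\begin{itemize}
\item For $v\in S$, let $\phi_v=\one_{\cO_v}$.
\item For $v\notin S\cup\Sigma$, let $\phi_v$ be spherical, with $W_{\phi_v}(1)=1$.
\item For $v\in\Sigma$ with $T_v$ split, let $W_{\phi_v}=\chi_v^{-1}\one_{\cO_v^\times}$.
\item For $v\in\Sigma$ with $T_v$ compact, let $\phi_v\neq0$ be a $\chi_v^{-1}$-eigenvector.
\end{itemize}
For $v\in\Sigma$ take $U_v$ torsion-free and fixing $\phi_v$.

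Let $\kappa\in H^r_{S,S}(\cO)$ correspond to a non-zero multiple of $\phi$. After multiplying $\kappa$ by a power of $p$ that kills the torsion of this module, we have $\mathsf T_\q\kappa=a_\q\kappa$ for \emph{all} $\q\notin S\cup\Sigma$.

\subsection{Construction}
Put $W=T(\A_f)\cap U$ and $s=|S|$. The group $T(F)$ acts by translations on $\R^r$, through the logarithms at the split archimedean places, and on $\R^S$, through the valuations. Let $Y=\R^r$ if $B$ is a division algebra, and $Y=\R^r/\R(1,\dots,1)$ otherwise. By the unit theorem and the finiteness of class numbers,
\[
T(F)\backslash\big(Y\times T(\A_f)/W\big)\quad\text{and}\quad T(F)\backslash\big(Y\times\R^S\times T(\A_f^S)/W^S\big)
\]
are finite unions of real tori. Orientations of $Y$ and $\R^S$ give fundamental classes
\[
\vartheta\in H_{r-i_0}\big(T(F),\Z[T(\A_f)/W]\big),\qquad
\vartheta_S\in H_{r-i_0+s}\big(T(F),\Z[T(\A_f^S)/W^S]\big),
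\]
both invariant under adelic translation.

For $v\in S$, view $\Z[F_v^\times/\cO_v^\times]$ as a space of functions on $F_v^\times$, and let $z_v$ be the cocycle $z_v(a)=\one_{a\cO_v}-\one_{\cO_v}$ with values in it. Up to sign, this is the extension class of the augmented chain complex of the line $\R$ with vertices $\Z$. Capping with it cuts a cycle along the midpoints of the edges. For a suitable orientation of $\R^S$, we thus have
\begin{equation}\label{eq:fund}
\vartheta=\Big(\bigcup_{v\in S}z_v\Big)\cap\vartheta_S.
\end{equation}

\begin{definition}
A \emph{deformation} consists of an integer $n\geq1$, a finite set $Q$ of primes outside $S\cup\Sigma$ at which $T$ splits, and a continuous homomorphism
\[
\Psi:T(F)\backslash T(\A)/T(F_\infty)\longrightarrow\Z/p^n
\]
that vanishes on the maximal compact subgroup of $T_v$ for every prime $v\notin S\cup Q$.
\end{definition}

Given a deformation, put $R=\cO[u]/(u^{p^n}-1)$, $I=(u-1)R$ and $\bchi=\chi u^{\Psi}$. Define $m=\otimes m_v$ by
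\[
m_v=\bchi_v\one_{\cO_v^\times}\quad(v\in S),\qquad
m_\q=\sum_{a\in(\cO_\q/\q)^\times}\bchi_\q(a)\begin{pmatrix}\varpi_\q&a\\0&1\end{pmatrix}U_\q\quad(\q\in Q),
\]
and $m_v=U_v$ otherwise. Let $d_0\in D$ be $1$ or $(\infty)-(0)$, according to the case. Then
\[
j:\Z[T(\A_f)/W]\longrightarrow\cM_{S,S}\otimes R,\qquad tW\longmapsto\bchi(t)\,d_0\otimes tm,
\]
is well defined and $T(F)$-equivariant. The \emph{theta element} is
\[
\Theta(\Psi)=\langle\kappa,j_*\vartheta\rangle\in R.
\]

\subsection{Interpolation}
For a character $\xi$ of finite order, let $\phi_{\xi,v}\in\pi_v$ be the vector defined by $m_v$ with $\xi$ in place of $\bchi$. Put
\begin{align*}
e_v(\xi_v)&=Z_v(\phi_{\xi,v},\xi_v)=\gamma(0,\xi_v^{-1},\mathbf e_v)&&(v\in S),\\
e_\q(\xi_\q)&=Z_\q(\phi_{\xi,\q},\xi_\q)/L(\tfrac12,\pi_\q\otimes\xi_\q)&&(\q\in Q).
\end{align*}
The second expression for $e_v$ is Tate's local functional equation. It shows that $e_v(\xi_v)\ne0$ if $\xi_v\ne1$.

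The cosets in $m_\q$ are those of $\mathsf T_\q$ other than $t_{\varpi_\q}^{\pm1}U_\q$. Hence
\begin{equation}\label{eq:euler}
e_\q(\chi_\q)=a_\q-\chi_\q(\varpi_\q)-\chi_\q(\varpi_\q)^{-1}.
\end{equation}
Write $L^*$ for a central value with the factors above $S\cup\Sigma\cup\{\infty\}$ removed. It vanishes exactly when the full central value does.

\begin{proposition}\label{prop:interp}
There is a constant $c\neq0$, independent of the deformation, such that the following holds for every $\cO$-algebra map $\rho:R\to\Qb$, with $\xi=\rho\circ\bchi$.
\begin{enumerate}
\item[(i)] If $B=M_2(F)$, then
\[
\rho(\Theta(\Psi))=c\,L^*(\pi\otimes\xi)\prod_{v\in S\cup Q}e_v(\xi_v).
\]
\item[(ii)] If $B$ is a division algebra and $\chi^2=1$, then
\[
\rho\big(\Theta(\Psi)\Theta(-\Psi)\big)=c\,L^*(\pi_K\otimes\xi)\prod_{v\in S\cup Q}\xi_v(-1)e_v(\xi_v)e_v(\xi_v^{-1}).
\]
\end{enumerate}
\end{proposition}

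\begin{proof}
Evaluation of $\kappa$ on $\bigotimes_{v\in S}\St_v$ is equivariant for $\prod_{v\in S}G_v$. So the value of $\kappa$ on $\rho(m)$ is a fixed multiple of the class of the harmonic $r$-form attached to $\phi_\xi=\otimes\phi_{\xi,v}$. Pairing with $\vartheta$ integrates this form against $\xi$ over the cycle defined by $T$. When $B=M_2(F)$ this is the Borel--Moore cycle from $0$ to $\infty$, and the form decays rapidly. Thus
\begin{equation}\label{eq:period}
\rho(\Theta(\Psi))=c_0P_\xi(\phi_\xi),\qquad
P_\xi(\varphi)=\int_{T(F)\backslash T(\A)}(\phi_\infty\otimes\varphi)(t)\,\xi(t)\,dt,
\end{equation}
where $c_0\neq0$ and $\phi_\infty$ do not depend on the deformation (see \cite{Hid,Dep,Mol}).

Up to scalars, the Kirillov function of $\phi_\infty$ is $\epsilon_v(y)|y|e^{-2\pi|y|}$ at a split real place, and $|y|^2K_0(4\pi|y|)$ at a complex place. Hence $Z_v(\phi_v,\chi_v)\ne0$ at these places. At the remaining real places $\pi^B_v$ is trivial. At a split $v\in\Sigma$ we have $Z_v(\phi_v,\xi_v)=1$, because $\xi_v/\chi_v$ is unramified. Part (i) is now the Euler factorisation of the Hecke integral.

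For (ii) we use Waldspurger's formula \cite[Prop.~7]{Wal85}. It expresses $P_\xi(\varphi)P_{\xi^{-1}}(\varphi')$ as a fixed non-zero constant times $L(\frac12,\pi_K\otimes\xi)$ times the product of the local terms
\[
\frac{L(1,\eta_{K/F,v})L(1,\pi_v,\mathrm{ad})}{\zeta_v(2)L(\frac12,\pi_{K,v}\otimes\xi_v)}\int_{T_v}\langle t\varphi_v,\varphi'_v\rangle\,\xi_v(t)\,dt,
\]
which equal $1$ for unramified data.

If $T_v$ is split, the pairing is a multiple of $\int W_\varphi(a)W_{\varphi'}(-a)\,d^\times a$. The integral over $T_v$ is then the same multiple of $\xi_v(-1)Z_v(\varphi_v,\xi_v)Z_v(\varphi_v',\xi_v^{-1})$. At $\q\in Q$, comparison with unramified data shows that the local term is exactly $\xi_\q(-1)e_\q(\xi_\q)e_\q(\xi_\q^{-1})$.

If $T_v$ is compact, then $\xi_v=\chi_v$, and the integral is a fixed multiple of $\langle\phi_v,\phi_v\rangle$. This is non-zero, since the $\chi_v$-eigenspace is a line that is paired with itself. Multiplying the local terms gives (ii).
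\end{proof}

\subsection{The leading term}

\begin{proposition}\label{prop:lead}
In either case of Proposition~\ref{prop:interp}, suppose that $\chi_v=1$ for all $v\in S$, and write $\cL_v=\cL_v(\pi,B,\epsilon)$. There is $b\in\cO$, independent of the deformation, such that $b\prod_v\cL_v(\ell_v)\in\cO$ for all $\ell_v\in X(F_v)$, and such that
\[
\Theta(\Psi)\equiv b\prod_{v\in S}\cL_v(\ell_v)\prod_{\q\in Q}e_\q(\chi_\q)\cdot(u-1)^s\pmod{I^{s+1}}
\]
whenever $\Psi_v=\ell_v\bmod p^n$ for all $v\in S$. Moreover, $b\ne0$ if and only if $L^*(\pi\otimes\chi)\ne0$ in case \textup{(i)}, or $L^*(\pi_K\otimes\chi)\neq0$ in case \textup{(ii)}.
\end{proposition}

\begin{proof}
The map $j$ is a tensor product over $R$ of maps $j_v$, for $v\in S$, and a map $j^S$. Here $j_v$ is multiplication by $\bchi_v$. It is equivariant once the action of $T_v$ on $\St_v\otimes R$ is twisted by $\bchi_v$. The same holds for $j^S$, and on $T(F)$ these twists multiply to $\epsilon$. By \eqref{eq:fund},
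\[
j_*\vartheta=\Big(\bigcup_{v\in S}\bchi_vz_v\Big)\cap j^S_*\vartheta_S.
\]
Subtracting the coboundary of $\one_{\cO_v}$ replaces $\bchi_vz_v$ by the cocycle
\[
a\longmapsto(\bchi_v-1)(\one_{a\cO_v}-\one_{\cO_v})-(\bchi_v(a)-1)\one_{a\cO_v}.
\]
This takes values in $\St_v\otimes I$. By \eqref{eq:cl}, it is congruent to $(u-1)c_{\ell_v}$ modulo $I^2$. Hence $\Theta(\Psi)\in I^s$, and to compute it modulo $I^{s+1}$ we may replace $\bchi$ by $\chi$ in $j^S$.

Let $j_0^S$ be the map attached to $Q=\emptyset$ and $\Psi=0$. As $\vartheta_S$ is invariant under translation by $t_{\varpi_\q}$, the reduction of $j^S_*\vartheta_S$ modulo $I$ is obtained from $j^S_{0*}\vartheta_S$ by applying
\[
\prod_{\q\in Q}\big(\mathsf T_\q-\chi_\q(\varpi_\q)-\chi_\q(\varpi_\q)^{-1}\big).
\]
Since $\kappa$ is an integral eigenclass, \eqref{eq:euler} gives
\[
\Theta(\Psi)\equiv\beta\big((\ell_v)_v\big)\prod_{\q\in Q}e_\q(\chi_\q)\cdot(u-1)^s,\qquad
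\beta\big((\ell_v)_v\big)=\Big\langle\kappa,\Big(\bigcup_vc_{\ell_v}\Big)\cap j^S_{0*}\vartheta_S\Big\rangle,
\]
where $\beta$ takes values in $\varprojlim\cO/p^n=\cO$.

The $c_{\ell_v}$ are restricted from $G(F)$, so $\beta$ is the value of $\kappa\cup\bigcup_vc_{\ell_v}$ on a fixed homology class. Cup products at different primes commute up to sign. We may therefore apply the defining relation of $\cL_v$ one prime at a time. This gives $\beta((\ell_v)_v)=b\prod_v\cL_v(\ell_v)$, with $b=\beta((\ord_v)_v)$.

Finally, $z_v$ and $c_{\ord_v}$ both vanish on $\cO_v^\times$, and they send $\varpi_v$ to $-\one_{\cO_v^\times}$ and $-\one_{\varpi_v\cO_v}$ respectively. So $c_{\ord_v}|_{T_v}$ is the image of $z_v$ under the equivariant map sending $\one_{\cO_v^\times}$ to $t_{\varpi_v}\phi_v$. As in \eqref{eq:period}, equation \eqref{eq:fund} now gives $b=c_0P_\chi(\phi)$. Since $Z_v(\one_{\cO_v},1)>0$, the last assertion follows from the factorisations used in Proposition~\ref{prop:interp}.
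\end{proof}

For $s\geq1$, the annihilator of $(u-1)^s$ in $R$ is generated by $1+u+\dots+u^{p^n-1}$. Therefore
\begin{equation}\label{eq:graded}
I^s/I^{s+1}\cong\cO/p^n,\quad\text{with generator }(u-1)^s.
\end{equation}

\section{Auxiliary characters}

\subsection{Prescribing the component at $\p$}

\begin{lemma}\label{lem:char}
Let $M\subset N$ be finite Galois extensions of $F$, with $\p$ totally split in $M$, and fix a prime $\fP\mid\p$ of $M$. Let $\psi$ be a Hecke character of $F$ of finite order such that $\psi^2$ factors through $\Gal(N/F)$. Suppose that $\psi$ is ramified at a prime $\fl\nmid p$ which is unramified in $N$. Then there is an integer $h\ge1$ with the following property.

For every $\ell\in X(F_\p)$ and $n\geq1$, there are infinitely many primes $\q$ of $F$, totally split in $N$ and with $\psi(\q)=-1$, for which there is a homomorphism
\[
\Psi:\A_M^\times/M^\times M_\infty^\times\to\Z/p^n
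\]
that is unramified outside $\p\q$, equals $h\ell$ at $\fP$, and vanishes at the other primes above $\p$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the group of elements of $M^\times$ that are units away from $\p$, and fix a basis of $\Z_p(1)$. The Kummer map
\[
\Gal\big(\overline\Q/N(\mu_{p^\infty})\big)\longrightarrow\Hom(\mathcal U,\Z_p)
\]
has open image. Indeed, $\mathcal U\otimes\Q_p$ injects into $H^1(N,\Q_p(1))$, and restriction to $N(\mu_{p^\infty})$ is injective on this group. Choose $h_0\geq1$ such that the image contains $h_0\Hom(\mathcal U,\Z_p)$, and choose $\tau$ mapping to $x\mapsto h_0\ell(x_\fP)$.

The field $N(\mu_{p^\infty},\mathcal U^{1/p^\infty})$ is unramified at $\fl$. Multiplying $\tau$ by an element of inertia at $\fl$ if necessary, we may therefore assume that $\psi(\tau)=-1$.

By Chebotarev's theorem, infinitely many primes $\fQ$ of $M$ of degree one have Frobenius $\tau$ in the compositum of $N(\mu_{p^n},\mathcal U^{1/p^n})$ and the field cut out by $\psi$. Let $\q$ be the prime of $F$ below $\fQ$. The $p^n$-th power residue symbol at $\fQ$ is a homomorphism $\log_\fQ:\cO_\fQ^\times\to\Z/p^n$ that agrees with $x\mapsto h_0\ell(x_\fP)$ on $\mathcal U$.

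Let $J$ be the group of ideles of $M$ that are units at the finite places away from $\p$. Then $\Psi_0(x)=h_0\ell(x_\fP)-\log_\fQ(x_\fQ)$ is a homomorphism on $J/\mathcal U$. This is a subgroup of the idele class group whose index $h_1$ is finite and depends only on $M$ and $\p$. Take $\Psi(x)=\Psi_0(x^{h_1})$ and $h=h_0h_1$.
\end{proof}

The next observation removes the factors at $\q$.

\begin{lemma}\label{lem:two}
Let $f_+,f_-:X(F_\p)\to\cO$ be polynomial functions, and let $d,h\ge1$. Suppose that for all $\ell$ and $n$ there is $a\in\cO$ with
\[
(a-2)^df_+(h\ell)\equiv(a+2)^df_-(h\ell)\equiv0\pmod{p^n}.
\]
Then $f_+=0$ or $f_-=0$.
\end{lemma}

\begin{proof}
One of $a-2$ and $a+2$ divides $4$ in $\cO$. So $4^df_+(h\ell)f_-(h\ell)$ is divisible by every $p^n$. Thus $f_+f_-$ vanishes on the Zariski dense set $hX(F_\p)$.
\end{proof}

\subsection{Non-vanishing}
We use the following two results.

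\begin{theorem}[{Friedberg--Hoffstein \cite[Thms.~A, B]{FH}}]\label{thm:FH}
Let $\sigma$ be a unitary cuspidal representation of $\mathrm{GL}_2(\A_F)$. Consider the quadratic Hecke characters $\psi$ with prescribed components at a given finite set of places. Suppose either that $\sigma$ is not self-dual, or that $\varepsilon(\frac12,\sigma\otimes\psi)=1$ for one such $\psi$. Then $L(\frac12,\sigma\otimes\psi)\ne0$ for infinitely many of them.
\end{theorem}

Note that $\pi\otimes\lambda$ is not self-dual if $\lambda^4\ne1$, since its central character is $\lambda^2$.

\begin{theorem}[{Hida \cite{Hid}}]\label{thm:Hida}
Let $\Q(\pi)$ be the Hecke field of $\pi$, let $\tau\in\operatorname{Aut}(\C/\Q(\pi))$, and let $\chi$ be a Hecke character of finite order. If $L(\frac12,\pi\otimes\chi)\ne0$, then $L(\frac12,\pi\otimes\chi^\tau)\ne0$.
\end{theorem}

\section{Base change}

Throughout this section, $B=M_2(F)$.

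\subsection{Comparing theta elements}
Call a pair $(\eta,\chi)$ of Hecke characters of finite order \emph{admissible} if $\eta$ has prime order $d$, if $\chi_\p=1$, and if $L(\frac12,\pi\otimes\chi\eta^i)\ne0$ for all $i$. Let $F'$ be the field cut out by $\eta$. The statement we want for such a pair is
\begin{equation}\label{eq:bc}
\Lambda_\fP\big(\pi_{F'},(\chi\circ\Nm)_\infty\big)=\Lambda_\p\big(\pi,(\chi\eta^i)_\infty\big)\quad\text{for all $\fP\mid\p$ and all $i$ with $\eta_\p^i=1$.}
\end{equation}

\begin{proposition}\label{prop:compare}
Let $(\eta_+,\chi_+)$ and $(\eta_-,\chi_-)$ be admissible, with the same $d$. Suppose that at some prime $\fl\nmid p$ the character $\chi_-$ is ramified, whilst $\eta_+,\eta_-,\chi_+$ and $\chi_-^2$ are unramified. Then \eqref{eq:bc} holds for at least one of the two pairs.
\end{proposition}

\begin{proof}
Let $(\eta,\chi)$ be either pair. Over $F$, fix toric data for the characters $\chi\eta^i$, with $S=\{\p\}$ and a common set $\Sigma$. Over $F'$, fix toric data for $\chi\circ\Nm$, using the primes above $\p$ and above $\Sigma$.

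Apply Lemma~\ref{lem:char} with $M=F$, with $\psi=\chi_-$, and with $N$ the field cut out by $\eta_+,\eta_-,\chi_+$ and $\chi_-^2$. Given $\ell$ and $n$, we obtain $\Psi$ and a prime $\q$ outside both sets $\Sigma$, with $\eta_\pm(\q)=1$ and $\chi_\pm(\q)=\pm1$. Let $\Theta_i$ be the theta element of $\chi\eta^i$ and $\Psi$, with $Q=\{\q\}$. Let $\Theta'$ be that of $\chi\circ\Nm$ and $\Psi\circ\Nm$, with $Q$ the set of $d$ primes above $\q$.

We compare these using Proposition~\ref{prop:interp}(i). For every $\xi$ we have
\[
L^*(\pi_{F'}\otimes\xi\circ\Nm)=\prod_iL^*(\pi\otimes\xi\eta^i).
\]
The factors at $\q$ match because $\q$ splits. By inductivity of $\gamma$-factors, those at $\p$ match up to a non-zero constant independent of $\xi$. Since the maps $\rho$ separate the elements of $R$, we get $\Theta'=c\prod_i\Theta_i$, with $c\ne0$ independent of $\ell$, $n$ and $\q$. Rescaling the classes $\kappa$ once and for all, we may assume that $c=1$.

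Write $\cL'_\fP$ and $\cL_i$ for the $\cL$-invariants on the two sides of \eqref{eq:bc}. The group $\Gal(F'/F)$ fixes $\pi_{F'}$ and $\chi\circ\Nm$. By transport of structure, $\sigma\cL'_\fP=\cL'_{\sigma\fP}$ for all $\sigma\in\Gal(F'/F)$.

If $\p$ splits, then all the $\cL'_\fP$ are the same element $\cL'$ of $V(F_\p)$. Proposition~\ref{prop:lead} and \eqref{eq:graded}, applied modulo $I^{d+1}$, give
\begin{equation}\label{eq:cong}
(a_\q\mp2)^df_\pm(h\ell)\equiv0\pmod{p^n}.
\end{equation}
Here $f_\pm=b'\cL'^{\,d}-\prod_ib_i\cL_i$, and the constants $b'$ and $b_i$ are non-zero by admissibility.

If $\p$ does not split, then $\eta_\p^i\neq1$ for $0<i<d$. For these $i$, Proposition~\ref{prop:interp}(i) with $\rho(u)=1$ shows that $\Theta_i$ is congruent modulo $I$ to a fixed non-zero multiple of $a_\q\mp2$. The multiplier is the theta element of the trivial deformation, so it lies in $\cO$. Working modulo $I^2$, we again get \eqref{eq:cong}, now with
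\[
f_\pm(\ell)=b'\cL'_\fP(\ell\circ\Nm)-b''\cL_0(\ell),\qquad b'b''\ne0.
\]

By Lemma~\ref{lem:two}, $f_\pm=0$ for one of the two pairs. In the split case, unique factorisation shows that every $\cL_i$ is proportional to $\cL'$. In the non-split case, the norm of $\cL'_\fP$ is proportional to $\cL_0$. But $\cL'_\fP$ is Galois invariant, so it lies in $V(F_\p)$ and its norm is $d\cL'_\fP$. In both cases \eqref{eq:bc} follows.
\end{proof}

\subsection{Independence of signs}

\begin{corollary}\label{cor:sign}
\begin{enumerate}
\item[(i)] The line $\Lambda_\p(\pi,\epsilon)$ does not depend on $\epsilon$.
\item[(ii)] There is a quadratic extension $K/F$, with any prescribed completions at $\p$ and at the archimedean places, for which Theorem~\ref{thmB} holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\epsilon_1$ and $\epsilon_2$ be signs, and let $\nu$ be a character of $F_\p^\times$ with $\nu^2=1$. Choose a Hecke character $\lambda$ of order $3$ with $\lambda_\p=1$, and a prime $\fl\nmid2p$ at which $\lambda$ is unramified. By Theorem~\ref{thm:FH}, there are quadratic characters $\psi_1\ne\psi_2$ with
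\[
\psi_{i,\infty}=\epsilon_i,\qquad\psi_{1,\p}=1,\qquad\psi_{2,\p}=\nu,\qquad L(\tfrac12,\pi\otimes\lambda\psi_i)\ne0.
\]
Then $(\psi_1\psi_2,\lambda\psi_1)$ is admissible.

We make this choice twice: first with $\psi_{1,\fl}=\psi_{2,\fl}$ trivial, and then with $\psi_{1,\fl}=\psi_{2,\fl}$ ramified. By Proposition~\ref{prop:compare}, one of the two pairs satisfies \eqref{eq:bc}. Taking $\nu=1$ gives (i), over every number field. We may then omit the signs from \eqref{eq:bc}, which gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Fix an embedding $\overline F\hookrightarrow\overline F_\p$ inducing $\fP$. Every solvable extension $F_1/F$ then has a distinguished prime above $\p$, and we write $\Lambda(F_1)$ for the Darmon period of $\pi_{F_1}$ there.

Choose $k\ge2$ such that the image of $\operatorname{Aut}(\C/\Q(\pi))$ in $\operatorname{Aut}(\mu_{d^\infty})=\Z_d^\times$ contains $1+d^k\Z_d$. The same $k$ works for every base change of $\pi$, since its Hecke field lies in $\Q(\pi)$. Let $\eta$ be a character cutting out $F'$.

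\begin{lemma}\label{lem:power}
If $\eta=\lambda^{d^k}$ for a Hecke character $\lambda$ with $\lambda_\p=1$, then $\Lambda(F')=\Lambda(F)$.
\end{lemma}

\begin{proof}
The order of $\lambda$ is $d^{k+1}$, so $\lambda^4\ne1$. Choose $\fl\nmid2p$ at which $\lambda$ is unramified. Theorem~\ref{thm:FH} gives quadratic characters $\psi_\pm$, trivial at $\p$, with $L(\frac12,\pi\otimes\lambda\psi_\pm)\ne0$. We may take $\psi_+$ unramified and $\psi_-$ ramified at $\fl$.

The characters $\lambda\psi_\pm\eta^i=\lambda^{1+id^k}\psi_\pm$ are conjugate to $\lambda\psi_\pm$ over $\Q(\pi)$. By Theorem~\ref{thm:Hida}, both pairs $(\eta,\lambda\psi_\pm)$ are admissible. Now apply Proposition~\ref{prop:compare}.
\end{proof}

Suppose first that $\eta$ is trivial at $\p$ and at the archimedean places. This covers the theorem for odd $d$. By Lemma~\ref{lem:roots}, there is a character $\mu$ of $d$-power order, trivial at $\p$, with the following property: if $F_1$ is the field cut out by $\mu^{d^k}$, then $F'F_1/F_1$ is trivial or satisfies the hypothesis of Lemma~\ref{lem:power}.

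Each step of degree $d$ in the cyclic extensions $F_1/F$ and $F'F_1/F'$ is cut out by the restriction of some $(\mu^{d^j})^{d^k}$. So Lemma~\ref{lem:power} applies to these steps too, and
\[
\Lambda(F)=\Lambda(F_1)=\Lambda(F'F_1)=\Lambda(F').
\]

Now let $F'/F$ be any quadratic extension. Choose $K$ as in Corollary~\ref{cor:sign}(ii), with the same completions as $F'$ at $\p$ and at infinity. The extensions $KF'/K$ and $KF'/F'$ split above these places. The case just treated gives
\[
\Lambda(F)=\Lambda(K)=\Lambda(KF')=\Lambda(F'),
\]
which completes the proof.\qed

\section{Quaternion algebras and Tate periods}

\subsection{Proof of Theorem \ref{thmA}}
By Corollary~\ref{cor:sign}, we may assume that $B$ is a division algebra. We must show that $\cL_B=\cL_\p(\pi,B,\epsilon)$ equals $\cL=\cL_\p(\pi)$.

For a character $\psi_v$ of $F_v^\times$ with $\psi_v^2=1$, put
\[
w_v(\psi_v)=\psi_v(-1)\,\varepsilon(\tfrac12,\pi_v\otimes\psi_v)\in\{\pm1\}.
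\]
For a global quadratic character we have $\varepsilon(\frac12,\pi\otimes\psi)=\prod_vw_v(\psi_v)$. We recall three local facts.
\begin{itemize}
\item If $\pi_v$ is unramified, then $w_v$ is identically $1$.
\item If $\pi_v$ is in the discrete series, then $w_v$ takes both values \cite{Wal91}.
\item Suppose that $K_v\subset B_v$ is the quadratic algebra of $\psi_{1,v}\psi_{2,v}$. Then $\pi_v^B$ has a non-zero $(K_v^\times,\psi_{1,v}\circ\Nm)$-equivariant functional if and only if $w_v(\psi_{1,v})w_v(\psi_{2,v})$ is the Hasse invariant of $B_v$ \cite{Tun,Sai}.
\end{itemize}

We prescribe local components of two quadratic characters $\psi_1$ and $\psi_2$. Where $B$ ramifies, choose them with $w_v(\psi_{1,v})=-w_v(\psi_{2,v})$. At the other real places let both equal $\epsilon_v$. At the other primes where $\pi$ ramifies, including $\p$, let both be trivial.

The number of places where $B$ ramifies is even and positive. So the two global root numbers are equal, and exchanging $\psi_{1,v}$ with $\psi_{2,v}$ at one such place changes both. We may thus assume that both are $1$. By Theorem~\ref{thm:FH}, we can choose $\psi_1$ and $\psi_2$ with $L(\frac12,\pi\otimes\psi_i)\ne0$.

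Let $K$ be the field cut out by $\psi_1\psi_2$, and put $\chi=\psi_1\circ\Nm_{K/F}$. Then $K$ is non-split wherever $B$ ramifies, so it embeds in $B$. It splits at $\p$ and at the archimedean places where $B$ splits. By the third local fact, $(K^\times/F^\times,\chi)$ satisfies the hypotheses of \S\ref{sec:theta}, with $S=\{\p\}$ and sign $\epsilon$. Moreover
\[
L(\tfrac12,\pi_K\otimes\chi)=L(\tfrac12,\pi\otimes\psi_1)L(\tfrac12,\pi\otimes\psi_2)\neq0.
\]

Fix a prime $\fl\nmid2p$ at which $\pi$ is unramified. Make the above choice twice, obtaining $\psi_i^\pm$ and $K_\pm$, with $\psi^+_{1,\fl}=\psi^+_{2,\fl}$ trivial and $\psi^-_{1,\fl}=\psi^-_{2,\fl}$ ramified. Apply Lemma~\ref{lem:char} with $M=K_+K_-$, with $\psi=\psi_1^-$, and with $N$ cut out by $\psi_1^+$, $\psi_2^+$ and $\psi_1^-\psi_2^-$. Given $\ell$ and $n$, we obtain $\q$ and $\Psi$.

For $K=K_\pm$, put $\Psi_K(x)=\Psi(x/\bar x)$ for $x\in\A_K^\times\subset\A_M^\times$. This homomorphism vanishes on $\A_F^\times$, and its components above $\p$ are $h\ell$ and $-h\ell$. It also vanishes at every non-split prime, since $x/\bar x$ is a unit there. So it is a deformation both for $K^\times/F^\times\subset G$ and for the diagonal torus of $\PGL_2$ over $K$. In the latter case we use the primes above $\p$, $\q$ and $\Sigma$. Call the two theta elements $\Theta_B$ and $\Theta_K$.

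Comparing the two parts of Proposition~\ref{prop:interp}, and rescaling the classes $\kappa$ once and for all, we find that
\[
\Theta_B(\Psi_K)\,\Theta_B(-\Psi_K)=u^e\,\Theta_K(\Psi_K)
\]
for some integer $e$. By Theorem~\ref{thmB}, both $\cL$-invariants of $\pi_K$ above $\p$ equal $\cL$. Reducing modulo $I^3$ and using Proposition~\ref{prop:lead}, we get
\[
(a_\q\mp2)^2f_\pm(h\ell)\equiv0\pmod{p^n},\qquad f_\pm=b_\pm^2\cL_B^2-b'_\pm\cL^2,
\]
with $b_\pm b'_\pm\ne0$. By Lemma~\ref{lem:two}, $\cL_B$ and $\cL$ are proportional. Both take the value $1$ on $\ord_\p$, so they are equal.\qed

\subsection{Proof of Theorem \ref{thmC}}
We use the following result.

\begin{theorem}[{Spie\ss{} \cite{Spi20}; Gehrmann--Rosso \cite[Thm.~4.1]{GR}}]\label{thm:real}
Conjecture~\ref{conj} holds when $F$ is totally real and $B=M_2(F)$.
\end{theorem}

By Theorem~\ref{thmA} we may take $B=M_2(F)$. By Theorem~\ref{thmB} we may replace $F$ by a quadratic extension, since this does not change $q_E$. Passing to the Galois closure in the cubic case, we may thus assume that there is a tower $F_0\subset F_1\subset\dots\subset F_t=F$ of cyclic extensions of prime degree.

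Since $j(E)$ has negative valuation at $\p$, a quadratic twist gives a modular curve $E_0/F_0$ with this $j$-invariant and with split multiplicative reduction below $\p$. After a further quadratic extension, we may assume that $E=E_0\times_{F_0}F$.

Fix an embedding $\overline F\hookrightarrow\overline F_\p$. By the Grunwald--Wang theorem in prime degree, there is a tower of \emph{totally real} fields $F_0=M_0\subset\dots\subset M_t=M$, with each step trivial or cyclic of prime degree, such that $M_i$ and $F_i$ have the same closure in $\overline F_\p$.

Both $FM/F$ and $FM/M$ are then towers of cyclic extensions of prime degree in which the distinguished prime splits. By Theorem~\ref{thmB}, the Darmon periods of $E_0$ over $F$, over $FM$ and over $M$ coincide. By Theorem~\ref{thm:real}, the last of these is spanned by $q_E$.\qed

\subsection{Concluding remarks}
\begin{enumerate}
\item We do not prove Conjecture~\ref{conj} for curves whose $j$-invariant is not totally real. For these, Theorem~\ref{thmA} reduces it to any single choice of $B$ and $\epsilon$.
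\item Proposition~\ref{prop:compare} allows $\p$ to be non-split in any prime degree. The restriction in Theorem~\ref{thmB} comes only from the construction of admissible pairs: characters that are Galois conjugate are either all trivial at $\p$ or all non-trivial there.
\item The argument needs integral theta elements and toric cycles of degree $r$. It therefore does not treat higher weights, or the $\cL$-invariants in higher cohomological degree of \cite{Geh21}.
\end{enumerate}

\appendix
\section{Roots of Hecke characters}

We prove the result from class field theory used in Theorem~\ref{thmB}.

\begin{lemma}\label{lem:roots}
Let $\eta$ be a Hecke character of $F$ of prime order $d$, trivial at $\p$ and at the archimedean places, and let $n=d^k$. There is a Hecke character $\mu$ of $d$-power order, trivial at $\p$, with the following property. If $F_1$ is the field cut out by $\mu^n$ and $\fP\mid\p$ is a prime of $F_1$, then $\eta\circ\Nm_{F_1/F}=\lambda^n$ for a Hecke character $\lambda$ with $\lambda_\fP=1$.
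\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of primes $v\ne\p$ that divide $2$ or at which $\eta$ ramifies, and let $j$ be large. By \cite[Ch.~X, Thm.~5]{AT}, there is a character $\mu$ of $d$-power order that is trivial at $\p$ and unramified of order $d^{k+j}$ at each $v\in\Sigma$. Then $\p$ splits completely in $F_1$, and the local degree of $F_1/F$ at each $v\in\Sigma$ is $d^j$.

The group $C=\A_{F_1}^\times/F_1^\times F_{1,\fP}^\times$ is compact. By Pontryagin duality, it suffices to show that $\eta\circ\Nm$ is trivial on $C[n]$.

Let $x$ be an idele representing an element of $C[n]$. There is $a\in F_1^\times$ with $x_w^n=a$ for all $w\ne\fP$. By \cite[Ch.~X, Thm.~1]{AT}, after multiplying $x$ by an element of $F_1^\times$, we may assume that $a=1$ or $a=(1+\zeta)^n$. Here $\zeta$ is a root of unity of $2$-power order with $\zeta+\zeta^{-1}\in F_1$. Since $F_1$ embeds in $F_\p$, the order of $\zeta$ is bounded independently of $j$. So for $w\neq\fP$, the element $x_w$ is an algebraic number of bounded degree, and it is a unit unless $w\mid2$.

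Let $v$ be the place of $F$ below $w$.
\begin{itemize}
\item If $v=\p$ or $v$ is archimedean, then $\eta_v=1$.
\item If $v\in\Sigma$ and $j$ is large enough, then $F_v(x_w)$ is a proper subfield of $F_{1,w}$. So the norm of $x_w$ is a $d$-th power in $F_v$.
\item At every other $v$, the character $\eta_v$ is unramified and $x_w$ is a unit.
\end{itemize}
In each case $\eta_v(\Nm x_w)=1$, as required.
\end{proof}

\end{document}
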